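\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\iu}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\EG}{E_{\mathrm G}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The accuracy of Hartree--Fock theory\\ for arbitrary two-body interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a universal constant, how far the ground-state energy of interacting fermions can lie below the lowest energy of a Gaussian (Hartree--Fock--Bogoliubov) state. For $n$ Majorana operators, any quadratic part, and any quartic part with coefficient vector $J$, the difference is at most $9\sqrt n\,\|J\|_2$, and this order is attained. It follows that the two-body density matrix of every $N$-fermion state lies within Hilbert--Schmidt distance $7\sqrt N$ of that of a mixture of Gaussian states. It also follows that Gaussian states capture a fraction of order $n^{-1/2}$ of the norm of every traceless Hamiltonian of this type, which is optimal. The proof rests on approximate measurements of the one-body observables that fluctuate strongly.
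\end{abstract}

\section{Introduction: The question, earlier work, and the idea of the proof}\label{sec:intro}

Hartree--Fock theory replaces the states of a system of fermions by those that obey Wick's rule. These are called quasi-free, or Gaussian. The pure ones, which include Slater determinants and BCS states, are the coherent states of the orthogonal group; see \cite{BLS}. In this paper we ask how much energy is lost by this replacement when nothing is known about the two-body interaction except its size.

For the Coulomb interaction the answer is well understood at leading order. \textit{Bach} \cite{Bach} and \textit{Graf and Solovej} \cite{GS} proved that the error for heavy atoms is small compared with the exchange energy. Their correlation estimates involve the quantity $\tr\gamma(1-\gamma)$, where $\gamma$ is the one-body density matrix, and they use a decomposition of the potential into squares of local densities. A general interaction has no such decomposition.

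For a general interaction, the best estimate we know is due to \textit{Christiansen} \cite{Chr}. He showed that the two-body density matrix of an $N$-fermion state has Hilbert--Schmidt norm $O(N)$, and that it differs from the Wick expression built from $\gamma$ by $O(\sqrt{N\tr\gamma(1-\gamma)})$. In the worst case the two bounds are of the same order, so they do not say that Hartree--Fock theory is accurate. In fact a single Gaussian state cannot do better, because the state may be a superposition of several macroscopically different mean fields.

For distinguishable particles there is a general answer. \textit{Brand\~ao and Harrow} \cite{BH} proved that product states approximate the ground-state energy of every two-body Hamiltonian on a graph of degree $D$, with an error $O(D^{-1/3})$ per interaction. Their argument conditions on measurements of some of the sites. It depends on the tensor-product structure, and it gives no information on an interaction that couples four arbitrary orbitals. Fermionic counterparts are known under permutation symmetry \cite{KZE} and, very recently, for quadratic Hamiltonians on graphs of high degree \cite{Neg}.

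The same question has been asked about relative errors. \textit{Bravyi, Gosset, K\"onig and Temme} \cite{BGKT} showed that Gaussian states achieve a fraction of order $1/(n\log n)$ of the largest eigenvalue of a traceless quartic Hamiltonian in $n$ Majorana operators. For the Sachdev--Ye--Kitaev (SYK) model they achieve only a fraction of order $n^{-1/2}$ \cite{HTS,HO}. A constant fraction is achieved for suitably sparse Hamiltonians \cite{HSHT}.

We prove an additive error bound of optimal order for all two-body interactions. It removes the factor $\sqrt N$ from the energy estimate implied by Christiansen's inequality, and it assumes no symmetry, geometry or sign. It also gives the optimal order $n^{-1/2}$ for the relative error, provided that the latter is measured against the operator norm.

\subsection{The systems to be considered}

Let $n$ be even, and let $\chi_1,\dots,\chi_n$ be self-adjoint operators on $\C^{2^{n/2}}$ with $\{\chi_j,\chi_k\}=2\delta_{jk}$. Up to an additive constant, every Hamiltonian of $n/2$ fermionic modes with two-body interactions has the form
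\begin{equation}\label{H}
H=\iu\sum_{j<k}h_{jk}\,\chi_j\chi_k-\sum_{j<k<l<m}J_{jklm}\,\chi_j\chi_k\chi_l\chi_m ,
\end{equation}
with real coefficients. Let $E_0(H)$ be its lowest eigenvalue, and let $\EG(H)$ be its lowest expectation value in a Gaussian state. With $\|J\|^2=\sum_{j<k<l<m}J_{jklm}^2$, we shall prove that
\begin{equation}\label{main0}
0\le \EG(H)-E_0(H)\le 9\sqrt n\,\|J\| .
\end{equation}
The coefficients $h_{jk}$ do not enter the bound. The interaction energy itself can be of order $n\|J\|$.

For example, suppose that $J$ has $r$ non-zero entries, of mean square at most one. A Majorana operator then occurs in $D=4r/n$ interaction terms on average, and \eqref{main0} says that the error per term is at most $18/\sqrt D$.

\subsection{Why approximate measurements lead to coherent states}

The idea comes from the study of particle tracks by \textit{Ballesteros, Benoist, Fraas and Fr\"ohlich} \cite{BBFF}. A particle emitted in an s-wave is a superposition of many classical motions. They subject it to approximate position measurements, described by Gaussian operators $V_q$. Each measurement sharpens the state and also disturbs it. The balance between sharpening and spreading singles out a stationary family of coherent states, and in terms of this family an arbitrary initial state behaves like a classical mixture.

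We use the same operators $V_q$, with the position replaced by an observable that is quadratic in the $\chi_j$. The stationary states of \cite{BBFF} solve a Riccati equation, which is available because the dynamics there is linear. We define ours variationally, as minimizers of
\[
\text{energy}\;+\;\kappa\times\text{distance from the coherent states},\qquad\kappa>0 .
\]
The following account is heuristic. If a quadratic observable has a large variance $\lambda$, measuring it with a small strength $s$ lowers the second term by about $\kappa s\lambda^2$. In a minimizer, the energy cost of the measurement must make up for this gain. We show that the total cost of measuring all observables of large variance is controlled by the deviation from Wick's rule. Hence a minimizer has few large variances. The anticommutation relations, in turn, force a state with few large variances to obey Wick's rule up to an error of order $\sqrt n$. The two estimates close on each other.

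Several ingredients have precedents. Measurements were used to remove correlations in \cite{BH}, and weak Gaussian observations serve this purpose for classical spins in \cite{Eldan}. That weak measurements of Lie algebra generators lead to coherent states is shown in \cite{Jackson}. Bounds on fluctuations by double commutators are familiar from \cite{DLS}. Lemma~\ref{lem:cubic} uses the cancellation of the leading term in the anticommutator of two cubic operators, as do \cite{Chr,HO}. The main new steps are Lemmas~\ref{lem:meas} and~\ref{lem:mono}.

\bigskip\noindent
\textbf{Organization of the paper.}\\
Sect.~\ref{sec:results} contains the notation and the results. In Sect.~\ref{sec:stat} we state two key lemmas and deduce the main theorem from them. They are proved in Sects.~\ref{sec:corr} and~\ref{sec:meas}. The remaining theorems are derived in Sect.~\ref{sec:cons}. Examples, including those that show optimality, are given in Sect.~\ref{sec:ex}. Two appendices contain algebraic identities and an auxiliary norm bound.

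\section{The setting in more detail, and summary of results}\label{sec:results}

We first describe the correlations of a state by antisymmetric tensors and recall what Gaussian states are. The main result is Theorem~\ref{thm:main}. Theorem~\ref{thm:mix} is its dual form, Theorem~\ref{thm:N} translates it to systems of $N$ particles, and Theorem~\ref{thm:norm} concerns relative errors.

Let $\Lambda^k=\Lambda^k\R^n$, with the inner product for which the vectors $e_{j_1}\wedge\dots\wedge e_{j_k}$, $j_1<\dots<j_k$, are orthonormal. Its norm is $\|\cdot\|$. The contraction $\iota_j$ is the adjoint of $x\mapsto e_j\wedge x$, so that $\sum_j\|\iota_jx\|^2=k\|x\|^2$ on $\Lambda^k$. Elements of $\Lambda^2$ are also regarded as antisymmetric matrices, and then
\[
\ip ab=\tfrac12\tr a^tb,\qquad \ip a{u\wedge v}=u^tav,\qquad \iota_ja=a^te_j .
\]
Each $J\in\Lambda^4$ defines a symmetric operator $\widehat J$ on $\Lambda^2$ by
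\begin{equation}\label{hat}
\ip a{\widehat Jb}=\ip J{a\wedge b};\qquad\text{one has}\quad \|\widehat J\|_\HS^2=6\|J\|^2 .
\end{equation}
We put $\chi(u)=\sum_ju_j\chi_j$ and, with sums over increasing indices,
\[
Q_2(a)=\iu\sum a_{jk}\chi_j\chi_k,\quad Q_3(t)=\iu\sum t_{jkl}\chi_j\chi_k\chi_l,\quad Q_4(J)=-\sum J_{jklm}\chi_j\chi_k\chi_l\chi_m .
\]
These three operators are self-adjoint, and $H=Q_2(h)+Q_4(J)$.

For a density matrix $\rho$ we write $\rho(X)=\tr\rho X$. We define $\Gamma=\Gamma_\rho\in\Lambda^2$ and $M=M_\rho\in\Lambda^4$ by $\ip\Gamma a=\rho(Q_2(a))$ and $\ip MJ=\rho(Q_4(J))$. Then $\|\Gamma\|_\op\le1$. We set
\begin{equation}\label{defs}
T=M-\tfrac12\Gamma\wedge\Gamma,\qquad \Delta=1-\Gamma^t\Gamma,\qquad \nu(\rho)=\tr\Delta=n-2\|\Gamma\|^2 .
\end{equation}
Thus $0\le\Delta\le1$ and $0\le\nu\le n$. A state is \textit{even} if it commutes with the parity operator. Averaging over parity does not change $\Gamma$ or $M$.

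\subsection{Reminder on fermionic coherent states}

For every $\Gamma\in\Lambda^2$ with $\|\Gamma\|_\op\le1$ there is a unique even state with this two-point function that obeys Wick's rule \cite{BLS}. It is called \textit{Gaussian}, and it has $T=0$. After an orthogonal change of the $\chi_j$ it equals $2^{-n/2}\prod_k(1+g_k\,\iu\chi_{2k-1}\chi_{2k})$, with $|g_k|\le1$. Hence it is a mixture of pure Gaussian states, and it is pure exactly when $\nu=0$. In particular, $\EG(H)$ is attained by a pure state. For an arbitrary state,
\begin{equation}\label{split}
\rho(H)=\ip h\Gamma+\tfrac12\ip\Gamma{\widehat J\Gamma}+\ip JT\ \ge\ \EG(H)+\ip JT ,
\end{equation}
because the first two terms are the energy of a Gaussian state.

\subsection{The main result}

\begin{theorem}\label{thm:main}
For all $h\in\Lambda^2$ and $J\in\Lambda^4$, and every density matrix $\rho$,
\[
\EG(H)\le\rho(H)+9\,\|J\|\sqrt{\nu(\rho)} .
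\]
In particular, \eqref{main0} holds.
\end{theorem}

The tensor $T$ of $\rho$ can have norm of order $n$, so the theorem does not follow by applying \eqref{split} to $\rho$. We shall apply \eqref{split} to a different state. The order of the bound is optimal; see Sect.~\ref{sec:ex}. We have not optimized the constant.

\subsection{The point of view of reduced density matrices}

\begin{theorem}\label{thm:mix}
For every density matrix $\rho$ there is a convex combination $\sigma$ of pure Gaussian states such that
\[
\Gamma_\sigma=\Gamma_\rho\qquad\text{and}\qquad\|M_\sigma-M_\rho\|\le9\sqrt{\nu(\rho)}\le9\sqrt n .
\]
\end{theorem}

A pure Gaussian state has $\|M\|$ of order $n$. Theorem~\ref{thm:mix} is therefore a de Finetti theorem with relative error $n^{-1/2}$, and it holds without any permutation symmetry.

To state it in the usual notation, let $c_p=\frac12(\chi_{2p-1}+\iu\chi_{2p})$, $1\le p\le n/2$, be the annihilation operators. For a Hermitian operator $W$ on $\Lambda^2\C^{n/2}$, put
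\[
\mathbb W=\sum_{p<q,\;r<s}W_{pq,rs}\,c_p^*c_q^*c_sc_r .
\]
The one- and two-body density matrices are defined by $\gamma_{pq}=\rho(c_q^*c_p)$ and $\tr W\gamma^{(2)}=\rho(\mathbb W)$. In a Gaussian state, $\gamma^{(2)}=\gamma\wedge\gamma+|\alpha\rangle\langle\alpha|$. Here $\gamma\wedge\gamma$ is the restriction of $\gamma\otimes\gamma$ to antisymmetric tensors, and $\alpha_{rs}=\rho(c_sc_r)$ is the pair wave function.

\begin{theorem}\label{thm:N}
\textup{(i)} For every state there are pure Gaussian states with data $(\gamma_i,\alpha_i)$, and probabilities $w_i$, such that $\gamma=\sum_iw_i\gamma_i$ and
\[
\Big\|\gamma^{(2)}-\sum_iw_i\big(\gamma_i\wedge\gamma_i+|\alpha_i\rangle\langle\alpha_i|\big)\Big\|_\HS\le7\sqrt{\tr\gamma(1-\gamma)} .
\]
For a state of $N$ particles the right side is at most $7\sqrt N$, whatever the number of modes.

\textup{(ii)} Let $H=\sum k_{pq}c_p^*c_q+\mathbb W$, with $k$ Hermitian and $W\ge0$. Let $E(N)$ be its lowest energy with $N$ particles, and let $E_{\mathrm{HF}}(N)$ be the lowest energy of a Slater determinant of $N$ particles. Then the lower convex envelope $E_{\mathrm{HF}}^{\,c}$ of $N\mapsto E_{\mathrm{HF}}(N)$ satisfies
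\[
E_{\mathrm{HF}}^{\,c}(N)-7\sqrt N\,\|W\|_\HS\le E(N)\le E_{\mathrm{HF}}(N).
\]
\end{theorem}

\subsection{What this says about approximation ratios}

\begin{theorem}\label{thm:norm}
For every $H$ of the form \eqref{H} there is a pure Gaussian state $\sigma$ with
\[
|\sigma(H)|\ge\frac{\|H\|_\op}{820\sqrt n} .
\]
\end{theorem}

By the SYK example, the exponent $1/2$ cannot be improved.

\medskip\noindent
\textbf{Remark.} Theorem~\ref{thm:norm} does not prescribe the sign of $\sigma(H)$. Whether the ratio $1/(n\log n)$ of \cite{BGKT} can be raised to $n^{-1/2}$ for the largest eigenvalue alone is not decided here. Also, our results assert that good Gaussian states exist; they do not provide an efficient way to find them.

\section{Stationary states, and proof of Theorem~\ref{thm:main}}\label{sec:stat}

Given a state, let $(a_\alpha)$ be an orthonormal basis of $\Lambda^2$ with $\widehat Ta_\alpha=\lambda_\alpha a_\alpha$. We shall see in \eqref{covbounds} that the variance of $Q_2(a_\alpha)$ lies between $\lambda_\alpha$ and $\lambda_\alpha+2$. We measure the large variances by
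\[
\Theta=\sum_{\lambda_\alpha>16}\lambda_\alpha^3 .
\]

\begin{lemma}\label{lem:wick}
Every state satisfies $\;8\|T\|^4\le\nu\,\big(\Theta+108\|T\|^2\big)$.
\end{lemma}

Fix $\kappa>0$ and define
\[
F(\rho)=\rho(H)+\kappa\,\nu(\rho).
\]
This function is continuous on the compact set of even states. We call its minimizers on that set \textit{stationary}.

\begin{lemma}\label{lem:meas}
Every stationary state satisfies $\;\kappa\,\Theta\le326\,\|J\|\,\|T\|$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\rho_*$ be stationary. With $T$ and $\nu$ referring to $\rho_*$, put
\[
e=\|J\|\,\|T\|,\qquad x=\kappa\nu,\qquad y=\|J\|^2/\kappa .
\]
We insert Lemma~\ref{lem:meas} into Lemma~\ref{lem:wick} and multiply by $\|J\|^4/8$. This gives
\[
e^4\le41\,xy^2e+14\,xye^2 .
\]
If $e>x$, it follows that $e^2\le41y^2+14ye$, and so $e\le(7+\sqrt{90})\,y\le17y$. In either case $e\le x+17y$. By \eqref{split},
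\[
F(\rho_*)\ge\EG(H)-e+x\ge\EG(H)-17\|J\|^2/\kappa .
\]
Any state $\rho$ has the same value of $F$ as its parity average. Therefore
\[
\EG(H)\le\rho(H)+\kappa\,\nu(\rho)+17\|J\|^2/\kappa .
\]
We take the infimum over $\kappa>0$ and use $2\sqrt{17}<9$.
\end{proof}

\section{Correlations in an arbitrary state, and proof of Lemma~\ref{lem:wick}}\label{sec:corr}

In this section $\rho$ is any state. Its covariance operator $C\ge0$ on $\Lambda^2$ is defined by
\[
\ip a{Cb}=\tfrac12\rho\big(\{Q_2(a),Q_2(b)\}\big)-\ip\Gamma a\ip\Gamma b .
\]
By \eqref{A1} and \eqref{A5} of Appendix~\ref{app:alg}, $Cb=b-\Gamma b\Gamma^t+\widehat Tb$. The map $b\mapsto\Gamma b\Gamma^t$ is a symmetric contraction on $\Lambda^2$. Hence
\begin{equation}\label{covbounds}
\widehat T\le C\le B,\qquad\text{where }B:=\widehat T+2\ge0 .
\end{equation}

\begin{lemma}\label{lem:cubic}
For all $u\in\R^n$ and $t\in\Lambda^3$,
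\[
\ip T{u\wedge t}^2\le(u^t\Delta u)\sum_j\ip{\iota_jt}{B\,\iota_jt}.
\]
\end{lemma}

\begin{proof}
Let $w_j=\ip\Gamma{\iota_jt}$, and consider the self-adjoint operator $\tau=Q_3(t)-\chi(w)$. By \eqref{A3} and \eqref{A4},
\[
\{\chi_j,\tau\}=2\big(Q_2(\iota_jt)-w_j\big),\qquad
\tau^2=\sum_j\big(Q_2(\iota_jt)-w_j\big)^2-2\|t\|^2 .
\]
The second identity and \eqref{covbounds} give $\rho(\tau^2)\le\sum_j\ip{\iota_jt}{B\iota_jt}$. The first shows that the linear functional $\ell(v)=\rho(\chi(v)\tau)$ on $\C^n$ is also equal to $-\rho(\tau\chi(v))$. Hence, by \eqref{A3} and \eqref{A6},
\[
\ell(u)=\tfrac12\rho\big([\chi(u),\tau]\big)=-\iu\big(\ip M{u\wedge t}-\ip\Gamma{u\wedge w}\big)=-\iu\ip T{u\wedge t}.
\]
We have $\rho(\chi(v)^*\chi(v))=v^*(1-\iu\Gamma)v$ and $\rho(\chi(v)\chi(v)^*)=v^*(1+\iu\Gamma)v$. The Cauchy--Schwarz inequality, applied to each of the two expressions for $\ell$, yields
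\[
|\ell(v)|^2\le\rho(\tau^2)\;v^*(1\mp\iu\Gamma)v\qquad\text{for both signs.}
\]
Write $u=v_++v_-$, with $v_\pm=\frac12(1\pm\iu\Gamma)u$. Since $\Delta\Gamma$ is antisymmetric,
\[
v_\pm^*(1\mp\iu\Gamma)v_\pm=\tfrac14u^t\Delta(1\pm\iu\Gamma)u=\tfrac14u^t\Delta u .
\]
Thus $|\ell(u)|\le|\ell(v_+)|+|\ell(v_-)|\le\big(\rho(\tau^2)\,u^t\Delta u\big)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wick}]
Take $u=e_i$ and $t=\iota_iT$ in Lemma~\ref{lem:cubic}. Then $\ip T{u\wedge t}=\|\iota_iT\|^2$ and $\iota_jt=\widehat T(e_i\wedge e_j)$. We take square roots, sum over $i$ and apply the Cauchy--Schwarz inequality:
\[
\big(4\|T\|^2\big)^2\le\nu\sum_{i,j}\ip{\widehat T(e_i\wedge e_j)}{B\,\widehat T(e_i\wedge e_j)}
=2\nu\sum_\alpha\big(\lambda_\alpha^3+2\lambda_\alpha^2\big).
\]
The last sum is at most $\Theta+18\sum_\alpha\lambda_\alpha^2$, which equals $\Theta+108\|T\|^2$ by \eqref{hat}.
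\end{proof}

The next lemma will control the disturbance caused by our measurements. It says that no mode takes part too strongly in the observables of large variance, and that an almost pure mode hardly takes part at all. For $K>0$, define the $n\times n$ matrix
\[
S_K=\sum_{\lambda_\alpha>K}\lambda_\alpha\,a_\alpha^ta_\alpha\ \ge0 .
\]
Note that $a^ta=aa^t=-a^2$ for $a\in\Lambda^2$.

\begin{lemma}\label{lem:mono}
Every state satisfies $S_{16}\le40\,\Delta$.
\end{lemma}

\begin{proof}
Let $K\ge16$ and $u\in\R^n$. In this proof, $\alpha$ runs over the indices with $\lambda_\alpha>K$, and $\beta$ over those with $\lambda_\beta>2K$. Put
\[
v_\alpha=a_\alpha^tu,\qquad t=\sum_\alpha v_\alpha\wedge a_\alpha,\qquad
z=u^tS_Ku=\sum_\alpha\lambda_\alpha|v_\alpha|^2 .
\]
Then $\sum_\alpha|v_\alpha|^2\le z/K$, and
\begin{equation}\label{zeq}
\ip T{u\wedge t}=\sum_\alpha\lambda_\alpha\ip{u\wedge v_\alpha}{a_\alpha}=z .
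\end{equation}
We have $\iota_jt=x_j-y_j$, where
\[
x_j=\sum_\alpha(v_\alpha)_j\,a_\alpha,\qquad y_j=\sum_\alpha v_\alpha\wedge a_\alpha^te_j .
\]
For the first part,
\begin{equation}\label{xpart}
\sum_j\ip{x_j}{Bx_j}=\sum_\alpha(\lambda_\alpha+2)|v_\alpha|^2\le(1+2/K)\,z .
\end{equation}

For the second part we use $B\le2K+2+\sum_\beta\lambda_\beta|a_\beta\rangle\langle a_\beta|$. The entries of $y_j$ are $Z_{kjl}-Z_{ljk}$, where $Z_{kjl}=\sum_\alpha(v_\alpha)_k(a_\alpha)_{jl}$. The $a_\alpha$ are orthonormal, so $\sum_{k,j,l}Z_{kjl}^2=2\sum_\alpha|v_\alpha|^2$. Hence
\[
\sum_j\|y_j\|^2\le2\sum_{k,j,l}Z_{kjl}^2\le4z/K .
\]
Next, $\ip{a_\beta}{y_j}$ is the $j$-th component of the vector $\sum_\alpha a_\alpha a_\beta^tv_\alpha$. Therefore
\[
\sum_j\ip{a_\beta}{y_j}^2\le\Big\|\sum_\alpha a_\alpha a_\alpha^t\Big\|_\op\sum_\alpha|a_\beta^tv_\alpha|^2
\le\frac{\|S_K\|_\op}K\sum_\alpha v_\alpha^ta_\beta a_\beta^tv_\alpha .
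\]
We multiply by $\lambda_\beta$ and sum over $\beta$. Altogether we obtain
\begin{equation}\label{ypart}
\sum_j\ip{y_j}{By_j}\le\Big(8+\frac8K+\frac{\|S_K\|_\op\|S_{2K}\|_\op}{K^2}\Big)z .
\end{equation}

Since $B\ge0$, the sum $\sum_j\ip{\iota_jt}{B\iota_jt}$ is at most twice the sum of \eqref{xpart} and \eqref{ypart}. We insert this and \eqref{zeq} into Lemma~\ref{lem:cubic}, and cancel a factor $z$ if $z>0$. As $u$ is arbitrary and $18+20/K\le20$,
\begin{equation}\label{boot}
S_K\le\Big(20+\frac{2\,\|S_K\|_\op\|S_{2K}\|_\op}{K^2}\Big)\Delta .
\end{equation}

Suppose that $S_{2K}\le40\Delta$. Then $\|S_{2K}\|_\op\le40$, and the bracket in \eqref{boot} is at most $20+\frac12\|S_K\|_\op$. Since $\Delta\le1$, this first gives $\|S_K\|_\op\le40$ and then $S_K\le40\Delta$. For large $K$ we have $S_K=0$. The lemma follows by downward induction along $K=16\cdot2^r$.
\end{proof}

\section{Measuring a stationary state, and proof of Lemma~\ref{lem:meas}}\label{sec:meas}

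Throughout this section $\rho$ is stationary. By \eqref{split}, $F=\Phi(\Gamma)+\ip JT$ for any state, where
\[
\Phi(\Gamma)=\ip h\Gamma+\tfrac12\ip\Gamma{\widehat J\Gamma}+\kappa\big(n-2\|\Gamma\|^2\big).
\]
The gradient of $\Phi$ at $\Gamma=\Gamma_\rho$ is the \textit{mean field}
\[
f=h+\widehat J\Gamma-4\kappa\Gamma\in\Lambda^2 .
\]
Let $f=U|f|$ be its polar decomposition as a matrix, with $U=0$ on $\ker f$. The matrix $U$ is real and antisymmetric, commutes with $|f|$, and has $\|U\|_\op\le1$. For $a\in\Lambda^2$, let $D_a$ be the derivation of the exterior algebra that extends $u\mapsto au$. It is antisymmetric, and $D_ab=ab-ba$ on $\Lambda^2$.

We first compare the gain from a measurement with its cost.

\begin{lemma}\label{lem:balance}
For every $a\in\Lambda^2$,
\[
4\kappa\|Ca\|^2\le\ip f{D_a^2\Gamma}+\ip{D_a\Gamma}{\widehat JD_a\Gamma}+\ip J{D_a^2T}.
\]
\end{lemma}

\begin{proof}
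We measure $L=Q_2(a)$ approximately. For $s>0$ and $q\in\R$, let
\[
V_q=(2\pi)^{-1/4}\exp\big[-\tfrac14(q-\sqrt s\,L)^2\big],\qquad\text{so that}\quad\int V_q^2\,\dd q=1 .
\]
The outcome $q$ has density $p(q)=\tr V_q\rho V_q>0$. The state after the measurement is $\rho_q=V_q\rho V_q/p(q)$, which is even. We write $\E$ for the average over $q$. Gaussian integration in an eigenbasis of $L$ gives
\begin{equation}\label{gaussint}
\bar\rho:=\E\rho_q=\exp\big(-\tfrac s8[L,[L,\,\cdot\,]]\big)\rho,\qquad
\E\,q\rho_q=\tfrac{\sqrt s}2\{L,\bar\rho\},\qquad
\E\,q^2=1+s\rho(L^2).
\end{equation}

Let $\Gamma_q$ be the two-point function of $\rho_q$, and let $\bar\Gamma,\bar M,\bar C$ refer to $\bar\rho$. The second formula in \eqref{gaussint} says that $\E\,q(\Gamma_q-\bar\Gamma)=\sqrt s\,\bar Ca$. By the Cauchy--Schwarz inequality,
\[
\E\|\Gamma_q-\bar\Gamma\|^2\ge s\|Ca\|^2+O(s^2).
\]
The energy is linear in the state, and $\nu=n-2\|\Gamma\|^2$. Stationarity therefore gives
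\begin{equation}\label{stat}
F(\rho)\le\E F(\rho_q)=F(\bar\rho)-2\kappa\,\E\|\Gamma_q-\bar\Gamma\|^2\le F(\bar\rho)-2\kappa s\|Ca\|^2+O(s^2).
\end{equation}
By the first formula in \eqref{gaussint} and by \eqref{A2}, we have $\bar\Gamma=\Gamma+\frac s2D_a^2\Gamma+O(s^2)$ and $\bar M=M+\frac s2D_a^2M+O(s^2)$. Hence
\[
F(\bar\rho)-F(\rho)=\tfrac s2\Big(\ip{h-4\kappa\Gamma}{D_a^2\Gamma}+\ip J{D_a^2M}\Big)+O(s^2).
\]
Finally, $D_a^2M=D_a^2T+\Gamma\wedge D_a^2\Gamma+D_a\Gamma\wedge D_a\Gamma$. We insert this into \eqref{stat}, divide by $s$, and let $s\to0$.
\end{proof}

The mean field can be arbitrarily large. However, modes with a large mean field are almost pure, as the next lemma shows.

\begin{lemma}\label{lem:cool}
$\tr(|f|\Delta)\le8\,\|J\|\,\|T\|$.
\end{lemma}

\begin{proof}
We mix $\rho$ weakly with the Gaussian state $\sigma$ whose two-point function is $\Gamma'=-U$. Let $P$ be the parity operator. For $0\le s\le1$, the operators
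\[
\chi_j(s)=\sqrt{1-s}\;\chi_j\otimes1+\sqrt s\;P\otimes\chi_j
\]
obey the same relations as the $\chi_j$. Their expectation values in $\rho\otimes\sigma$ thus define an even state $\rho_s$, with $\rho_0=\rho$. Because $\rho$ and $\sigma$ are even,
\[
\Gamma_s=(1-s)\Gamma+s\Gamma',\qquad
M_s=(1-s)^2M+s(1-s)\,\Gamma\wedge\Gamma'+\tfrac12s^2\,\Gamma'\wedge\Gamma' .
\]
Hence $T_s=(1-s)^2T$. The derivative of $F(\rho_s)$ at $s=0$ is non-negative, that is,
\[
\ip f{\Gamma'-\Gamma}-2\ip JT\ge0 .
\]
Since $\ip f{\Gamma'}=-\frac12\tr|f|$, this reads $\frac12\tr|f|+\ip f\Gamma\le-2\ip JT$.

From $(\Gamma+U)^t(\Gamma+U)\ge0$ we get $\Delta\le2+\Gamma^tU+U^t\Gamma$. Therefore
\[
\tr(|f|\Delta)\le2\tr|f|+4\ip f\Gamma\le-8\ip JT .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:meas}]
We apply Lemma~\ref{lem:balance} to $a=a_\alpha$, multiply by $\lambda_\alpha$, and sum over the indices with $\lambda_\alpha>16$. All sums over $\alpha$ below have this range. We write $D_\alpha=D_{a_\alpha}$ and $S=S_{16}$. By \eqref{covbounds}, $\|Ca_\alpha\|\ge\ip{a_\alpha}{Ca_\alpha}\ge\lambda_\alpha$. The left side is thus at least $4\kappa\Theta$. We estimate the three terms on the right side in turn.

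\smallskip
\textit{First term.} We have
\[
\sum_\alpha\lambda_\alpha D_\alpha^2\Gamma=-S\Gamma-\Gamma S-2\sum_\alpha\lambda_\alpha a_\alpha\Gamma a_\alpha .
\]
Write $f^t=|f|^{1/2}U^t|f|^{1/2}$. The Cauchy--Schwarz inequality for the trace gives
\[
|\tr f^ta\Gamma a|\le\tr(|f|a^ta),\qquad
|\tr f^t\Gamma S|=|\tr f^tS\Gamma|\le\big(\tr|f|S\big)^{1/2}\big(\tr|f|\Gamma^tS\Gamma\big)^{1/2}.
\]
By Lemma~\ref{lem:mono}, $S\le40\Delta$. Since $\Gamma$ commutes with $\Delta$, also $\Gamma^tS\Gamma\le40\,\Gamma^t\Delta\Gamma\le40\Delta$. With Lemma~\ref{lem:cool} we obtain
\[
\sum_\alpha\lambda_\alpha\ip f{D_\alpha^2\Gamma}\le\tfrac12(40+40+80)\tr(|f|\Delta)\le640\,\|J\|\,\|T\| .
\]

\smallskip
\textit{Second term.} The operator $A:a\mapsto a\Gamma-\Gamma a$ on $\Lambda^2$ has norm at most $2$. Let $T_+=\sum_\alpha\lambda_\alpha|a_\alpha\rangle\langle a_\alpha|$. By \eqref{hat},
\[
\sum_\alpha\lambda_\alpha\ip{D_\alpha\Gamma}{\widehat JD_\alpha\Gamma}=\tr\big(\widehat JAT_+A^t\big)\le4\|\widehat J\|_\HS\|\widehat T\|_\HS=24\,\|J\|\,\|T\| .
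\]

\smallskip
\textit{Third term.} On $\Lambda^4\subset(\R^n)^{\otimes4}$, the operator $D_a$ is the sum of four copies of $a$, one for each tensor factor. Hence, for $X\in\Lambda^4$,
\[
\sum_\alpha\lambda_\alpha\|D_\alpha X\|^2\le16\,\|S\|_\op\|X\|^2\le640\,\|X\|^2 .
\]
It follows that
\[
\sum_\alpha\lambda_\alpha\ip J{D_\alpha^2T}=-\sum_\alpha\lambda_\alpha\ip{D_\alpha J}{D_\alpha T}\le640\,\|J\|\,\|T\| .
\]

Adding the three bounds gives $4\kappa\Theta\le1304\,\|J\|\,\|T\|$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:mix}, \ref{thm:N} and~\ref{thm:norm}}\label{sec:cons}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Let $\mathcal K\subset\Lambda^2\oplus\Lambda^4$ be the set of pairs $(\Gamma_\sigma,M_\sigma+R)$, where $\sigma$ is a convex combination of pure Gaussian states and $\|R\|\le9\sqrt{\nu(\rho)}$. This set is convex and compact. If it did not contain $(\Gamma_\rho,M_\rho)$, some linear functional $(h,J)$ would take a smaller value at that point than anywhere on $\mathcal K$. For the corresponding Hamiltonian this means $\rho(H)<\EG(H)-9\|J\|\sqrt{\nu(\rho)}$, contrary to Theorem~\ref{thm:main}.
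\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:N}]
(i) A unitary change of orbitals acts orthogonally on the $\chi_j$, so we may assume that $\gamma$ is diagonal. Then $|\Gamma_{2p-1,2p}|=|2\gamma_{pp}-1|$, and \eqref{defs} gives
\[
\nu\le n-2\sum_p(2\gamma_{pp}-1)^2=8\tr\gamma(1-\gamma).
\]
Write $c_p=\chi(v_p)$. The vectors $\sqrt2\,v_p$ and $\sqrt2\,\bar v_p$ form an orthonormal basis of $\C^n$. Up to a constant, $\mathbb W$ has the form \eqref{H}, with
\[
J=-\sum_{p<q,\;r<s}W_{pq,rs}\;\bar v_p\wedge\bar v_q\wedge v_s\wedge v_r,\qquad\text{so}\quad\|J\|=\tfrac14\|W\|_\HS .
\]
Let $\sigma$ be given by Theorem~\ref{thm:mix}. It has the same $\Gamma$ as $\rho$, and hence the same $\gamma$. Moreover,
\[
|\rho(\mathbb W)-\sigma(\mathbb W)|=|\ip J{M_\rho-M_\sigma}|\le\tfrac{9\sqrt8}4\,\|W\|_\HS\sqrt{\tr\gamma(1-\gamma)} .
\]
Since $9\sqrt8/4<7$, the claim follows by taking the supremum over Hermitian $W$ with $\|W\|_\HS=1$.

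(ii) The upper bound is the variational principle. For the lower bound, apply (i) to a ground state with $N$ particles. The resulting mixture has mean particle number $N$, and its energy is at most $E(N)+7\sqrt N\|W\|_\HS$. Replace its $i$-th component by the Gaussian state with data $(\gamma_i,0)$. This lowers the energy of that component by $\ip{\alpha_i}{W\alpha_i}\ge0$. The new component is a mixture of Slater determinants made of eigenvectors of $\gamma_i$. We thus obtain a mixture of Slater determinants with mean particle number $N$. By Jensen's inequality, its energy is at least $E^{\,c}_{\mathrm{HF}}(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Let $G$ be the maximum of $|\sigma(H)|$ over Gaussian states. It is attained by a pure one. Applying \eqref{main0} to $H$ and to $-H$ gives $\|H\|_\op\le G+9\sqrt n\|J\|$. By Lemma~\ref{lem:groth} of Appendix~\ref{app:groth}, $\|J\|\le91G$. Hence $\|H\|_\op\le820\sqrt n\,G$.
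\end{proof}

\section{Examples}\label{sec:ex}

\begin{enumerate}
\item \textbf{Independent clusters.}\\
On four modes let $H_1=-(c_1c_2c_3c_4+\text{h.c.})$. This operator is purely quartic in eight Majorana operators, with $\|J\|^2=1/8$. Its ground state is unique and has energy $-1$. It is an equal superposition of the empty and the filled state, so it has $\Gamma=0$ and is not Gaussian. By compactness, $\delta:=\EG(H_1)+1>0$.

Let $H$ be the sum of $k$ copies of $H_1$ on disjoint sets of modes. The restriction of a Gaussian state to one cluster is Gaussian. Hence
\[
\EG(H)-E_0(H)\ge k\delta=\delta\sqrt n\,\|J\| .
\]
Thus \eqref{main0} is optimal up to the constant. By duality, so is Theorem~\ref{thm:mix}.

\item \textbf{The SYK model.}\\
Let $h=0$, and let the coefficients $J_{jklm}$ be independent centered Gaussian variables of variance $\binom n4^{-1}$. Hastings and O'Donnell \cite{HO} proved that there is $c>0$ such that the largest eigenvalue is at least $c\sqrt n$ with probability tending to one. By symmetry, the same holds for $-E_0$.

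Gaussian states reach only a bounded value \cite{HTS,HO}. Indeed, for a unit vector $a\in\Lambda^2$, the variable $\ip a{\widehat Ja}$ is Gaussian with variance $O(n^{-4})$. A union bound over a $\frac14$-net of at most $9^{n^2/2}$ unit vectors gives $\|\widehat J\|_\op=O(1/n)$ with high probability. Then $|\sigma(H)|\le\frac n4\|\widehat J\|_\op=O(1)$ for every Gaussian $\sigma$.

It follows that the exponent in Theorem~\ref{thm:norm} is optimal. Now take disjoint copies of one such Hamiltonian on $k$ Majorana operators, rescaled so that its coefficients have mean square one. Here $D=\binom{k-1}3$, and for large $k$ the error per term is of order $D^{-1/2}$. So the bound $18/\sqrt D$ of Sect.~\ref{sec:intro} is also of optimal order.

\item \textbf{Lattice fermions with many neighbors.}\\
On a $D$-regular graph with $L$ vertices, let
\[
H=\sum_{x,y}k_{xy}\,c_x^*c_y+\sum_{\text{edges }xy}U_{xy}\,c_x^*c_x\,c_y^*c_y,\qquad|U_{xy}|\le1/D .
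\]
The Hermitian matrix $k$ is arbitrary, and the $U_{xy}$ may have either sign. Here $\|W\|_\HS^2\le L/(2D)$ and $\tr\gamma(1-\gamma)\le L/4$. Theorem~\ref{thm:N}(i) gives
\[
\frac{\EG(H)-E_0(H)}L\le\frac{5}{2\sqrt D},
\]
uniformly in the volume and in the hopping.
\end{enumerate}

\appendix

\section{Algebraic identities}\label{app:alg}

For $a,b\in\Lambda^2$, $t\in\Lambda^3$, $x\in\Lambda^k$ with $k\in\{2,4\}$, and $u,w\in\R^n$, we have
\begin{gather}
\tfrac12\{Q_2(a),Q_2(b)\}=\ip ab+Q_4(a\wedge b),\label{A1}\\
[Q_2(a),Q_k(x)]=2\iu\,Q_k(D_ax),\label{A2}\\
\begin{gathered}
\{\chi_j,Q_3(t)\}=2Q_2(\iota_jt),\qquad[\chi(u),Q_3(t)]=-2\iu\,Q_4(u\wedge t),\\
[\chi(u),\chi(w)]=-2\iu\,Q_2(u\wedge w),
\end{gathered}\label{A3}\\
Q_3(t)^2=\sum_jQ_2(\iota_jt)^2-2\|t\|^2 .\label{A4}
\end{gather}
The first three are bilinear and can be checked on monomials. Two monomials with index sets $I$ and $I'$ commute if $|I||I'|-|I\cap I'|$ is even, and anticommute otherwise. For \eqref{A2} one also uses $[Q_2(a),\chi(u)]=2\iu\chi(au)$ and the Leibniz rule.

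To prove \eqref{A4}, note that two distinct cubic monomials commute only if they share exactly one index $j$. In that case
\[
(\iu\chi_j\chi_k\chi_l)(\iu\chi_j\chi_m\chi_p)=(\iu\chi_k\chi_l)(\iu\chi_m\chi_p).
\]
Hence $Q_3(t)^2=\|t\|^2+\sum_jQ_4(\iota_jt\wedge\iota_jt)$. Now use \eqref{A1} and $\sum_j\|\iota_jt\|^2=3\|t\|^2$.

The entries of $\frac12\Gamma\wedge\Gamma$ are $\Gamma_{jk}\Gamma_{lm}-\Gamma_{jl}\Gamma_{km}+\Gamma_{jm}\Gamma_{kl}$. Contracting this expression with $a\wedge b$ and with $u\wedge t$ gives
\begin{gather}
\ip{\tfrac12\Gamma\wedge\Gamma}{a\wedge b}=\ip\Gamma a\ip\Gamma b-\ip a{\Gamma b\Gamma^t},\label{A5}\\
\ip{\tfrac12\Gamma\wedge\Gamma}{u\wedge t}=\ip\Gamma{u\wedge w},\qquad\text{where }w_j=\ip\Gamma{\iota_jt}.\label{A6}
\end{gather}

\section{A lower bound on Gaussian expectation values}\label{app:groth}

We use Haagerup's form of the non-commutative Grothendieck inequality \cite{Haa}. It states that for every bounded bilinear form $b$ on a $C^*$-algebra there are states $\varphi_1,\varphi_2,\psi_1,\psi_2$ such that
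\[
|b(X,Y)|\le\|b\|\,\big(\varphi_1(X^*X)+\varphi_2(XX^*)\big)^{1/2}\big(\psi_1(Y^*Y)+\psi_2(YY^*)\big)^{1/2}.
\]

\begin{lemma}\label{lem:groth}
If $|\sigma(H)|\le G$ for all Gaussian states $\sigma$, then $\|J\|\le91\,G$.
\end{lemma}

\begin{proof}
Adding the energies of the Gaussian states with two-point functions $\Gamma$ and $-\Gamma$ gives $|\ip\Gamma{\widehat J\Gamma}|\le2G$ whenever $\|\Gamma\|_\op\le1$. By polarization,
\[
|\ip x{\widehat Jy}|\le4G\,\|x\|_\op\|y\|_\op\qquad\text{for }x,y\in\Lambda^2 .
\]
Extend this form to all complex $n\times n$ matrices, bilinearly, by taking antisymmetric parts. Splitting into real and imaginary parts shows that the extension has norm at most $16G$.

Let $\Upsilon$ be the real part of the sum of the four density matrices provided by Haagerup's theorem. It is real and positive semidefinite, with $\tr\Upsilon=4$. For $x,y\in\Lambda^2$,
\[
|\ip x{\widehat Jy}|\le16G\,\big(\tr\Upsilon x^tx\big)^{1/2}\big(\tr\Upsilon y^ty\big)^{1/2}.
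\]
After an orthogonal change of basis, $\Upsilon$ is diagonal with entries $\Upsilon_1\ge\Upsilon_2\ge\dots$. Fix $i<j$, and take
\[
x=e_i\wedge e_j,\qquad y=\sum_{k,l:\;j<k<l}J_{ijkl}\;e_k\wedge e_l .
\]
Then $\ip x{\widehat Jy}=\|y\|^2$, while $\tr\Upsilon x^tx\le2\Upsilon_i$ and $\tr\Upsilon y^ty\le2\Upsilon_j\|y\|^2$. Hence $\|y\|^2\le1024\,G^2\,\Upsilon_i\Upsilon_j$. Summing over $i<j$ gives $\|J\|^2\le8192\,G^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLS} V. Bach, E. H. Lieb and J. P. Solovej, ``Generalized Hartree--Fock theory and the Hubbard model'', J. Stat. Phys. \textbf{76}, 3--89 (1994).

\bibitem{Bach} V. Bach, ``Error bound for the Hartree--Fock energy of atoms and molecules'', Commun. Math. Phys. \textbf{147}, 527--548 (1992).

\bibitem{GS} G. M. Graf and J. P. Solovej, ``A correlation estimate with applications to quantum systems with Coulomb interactions'', Rev. Math. Phys. \textbf{6}, 977--997 (1994).

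\bibitem{Chr} M. R. Christiansen, ``Hilbert--Schmidt estimates for fermionic 2-body operators'', arXiv:2305.00834.

\bibitem{BH} F. G. S. L. Brand\~ao and A. W. Harrow, ``Product-state approximations to quantum states'', Commun. Math. Phys. \textbf{342}, 47--80 (2016).

\bibitem{KZE} C. Krumnow, Z. Zimbor\'as and J. Eisert, ``A fermionic de Finetti theorem'', J. Math. Phys. \textbf{58}, 122204 (2017).

\bibitem{Neg} A.-R. Negari, F. Salek, Z. Zimbor\'as, A. Harrow, P. Hayden and J. Eisert, ``Approximation theorems for fermionic Gaussian states'', arXiv:2610.01860.

\bibitem{BGKT} S. Bravyi, D. Gosset, R. K\"onig and K. Temme, ``Approximation algorithms for quantum many-body problems'', J. Math. Phys. \textbf{60}, 032203 (2019).

\bibitem{HTS} A. Haldar, O. Tavakol and T. Scaffidi, ``Variational wave functions for Sachdev--Ye--Kitaev models'', Phys. Rev. Research \textbf{3}, 023020 (2021).

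\bibitem{HO} M. B. Hastings and R. O'Donnell, ``Optimizing strongly interacting fermionic Hamiltonians'', Proc. 54th ACM Symposium on Theory of Computing, 776--789 (2022).

\bibitem{HSHT} Y. Herasymenko, M. Stroeks, J. Helsen and B. Terhal, ``Optimizing sparse fermionic Hamiltonians'', Quantum \textbf{7}, 1081 (2023).

\bibitem{BBFF} M. Ballesteros, T. Benoist, M. Fraas and J. Fr\"ohlich, ``The appearance of particle tracks in detectors'', Commun. Math. Phys. \textbf{385}, 429--463 (2021).

\bibitem{Eldan} R. Eldan, ``Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation'', Probab. Theory Relat. Fields \textbf{176}, 737--755 (2020).

\bibitem{Jackson} C. S. Jackson, ``How to implement the generalized-coherent-state POVM via nonadaptive continuous isotropic measurement'', arXiv:1903.02045.

\bibitem{DLS} F. J. Dyson, E. H. Lieb and B. Simon, ``Phase transitions in quantum spin systems with isotropic and nonisotropic interactions'', J. Stat. Phys. \textbf{18}, 335--383 (1978).

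\bibitem{Haa} U. Haagerup, ``The Grothendieck inequality for bilinear forms on $C^*$-algebras'', Adv. Math. \textbf{56}, 93--116 (1985).

\end{thebibliography}
\end{document}
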